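# Purely absolutely continuous spectrum for multidimensional quasi-periodic and moiré Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Eliasson's absolute continuity theorem to every dimension. For an analytic quasi-periodic potential and almost every frequency matrix, the spectrum is purely absolutely continuous at high energy, and at all energies if the coupling is small. In the plane we prove the small-coupling result under an explicit Diophantine condition, which covers twisted bilayers and the octagonal, decagonal and dodecagonal quasicrystals. We also treat the planar two-scale operator $-\Delta+\varepsilon^{-1}v(x,x/\varepsilon)+W(x)$ for incommensurate $\varepsilon$.

## 1. Introduction

Motivated by moiré materials, Cancès, Garrigue and Gontier [CGG] study
$$H^\varepsilon=-\Delta+\varepsilon^{-1}v(x,x/\varepsilon)+W(x).$$
Here $v$ and $W$ are periodic in each variable with respect to a lattice $\mathbb L$, and $v$ has zero mean in its second variable. They assume $1/\varepsilon\in\mathbb N$ and leave the incommensurate case open. Their one-dimensional computations suggest that states are delocalized for small $\varepsilon$.

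This is an instance of a basic question about the operators
$$H=-\Delta+\lambda V(\theta+\omega^{T}x)\quad\text{on }L^2(\mathbb R^d),$$
where $V$ is a real-analytic, real-valued function on $\mathbb T^b=(\mathbb R/2\pi\mathbb Z)^b$ and $\omega$ is a real $d\times b$ matrix. Is the spectrum *purely* absolutely continuous when the potential is weak or the energy is high?

### Previous results

For periodic potentials the spectrum is always purely absolutely continuous (Thomas [T]). For $d=1$ and Diophantine frequencies the answer is yes, by Eliasson [E], following Dinaburg and Sinai [DS]. For $d\ge2$, the best results I know are these.

- Karpeshina and Shterenberg [KS] treat trigonometric polynomials in the plane with frequencies in $\mathbb Z^2+\alpha\mathbb Z^2$. Karpeshina, Parnovski and Shterenberg [KPS] treat trigonometric polynomials in any dimension, for almost every $\omega$. Both prove that the absolutely continuous spectrum *contains* a half-line. Neither excludes singular spectrum there, a problem raised in [KPS].
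- Shi [S] excludes eigenvalues in a bounded energy window, at small coupling and for most block-diagonal $\omega$. He conjectures pure absolute continuity in that setting.

### New results

**Theorem A.** Let $b>d\ge2$ and let $V$ be analytic. For almost every $\omega\in\mathbb R^{d\times b}$ there are $\lambda_*>0$ and $E_*<\infty$ such that, for every $\theta$:

(a) if $|\lambda|\le\lambda_*$, the whole spectrum of $H$ is purely absolutely continuous;

(b) if $|\lambda|\le1$, the spectrum of $H$ in $(E_*,\infty)$ is purely absolutely continuous;

(c) if $|\lambda|\le\lambda_*$, the lattice operator $\Delta+\lambda V(\theta+\omega^Tx)$ on $\ell^2(\mathbb Z^d)$ has purely absolutely continuous spectrum.

Since $V$ is arbitrary, (b) involves no smallness assumption.

**Theorem B.** Let $d=2$, and suppose that for some $c_0>0$ and $\tau<3/2$,
$$|\omega n|\ge c_0|n|^{-\tau}\qquad(n\in\mathbb Z^b\setminus\{0\}).\tag{1}$$
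For every analytic $V$ there is $\lambda_*>0$ such that $H$ has purely absolutely continuous spectrum for all $|\lambda|\le\lambda_*$ and all $\theta$.

**Theorem C.** Let $d=2$ and let $v,W$ be analytic. Fix $c_0>0$, $\tau<3/2$ and $E_*<\infty$. If $\varepsilon>0$ is small enough and $\operatorname{dist}(l/\varepsilon,\mathbb Z)\ge c_0l^{-\tau}$ for all integers $l\ge1$, then the spectrum of $H^\varepsilon$ below $E_*$ is purely absolutely continuous.

Condition (1) forces $b\le4$. It holds for the following frequency modules $\omega\mathbb Z^4\subset\mathbb R^2=\mathbb C$.

- *Quasicrystals:* $\mathbb Z[e^{2\pi i/p}]$ with $p=5,8,12$. The field norm gives $\tau=1$.
- *Mismatched layers:* $\mathbb L^*+\alpha\mathbb L^*$, for almost every $\alpha$ and, by Roth's theorem, every real algebraic irrational $\alpha$.
- *Twisted layers:* $\mathcal O+e^{i\vartheta}\mathcal O$, with $\mathcal O$ the square or hexagonal lattice, for almost every $\vartheta$. The identity
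$$m+e^{i\vartheta}m'=e^{i\vartheta/2}\cos\tfrac\vartheta2\,\big[(m+m')+i\tan\tfrac\vartheta2\,(m'-m)\big]$$
reduces this to the previous case, with $\alpha=\tan\frac\vartheta2$ or $\alpha=3^{-1/2}\tan\frac\vartheta2$.

The null set in Theorem A may depend on $V$. We make no claim about spectral gaps.

### Method

We work with the Aubry dual matrices on $\mathbb Z^b$,
$$\widehat H(k)_{nm}=|k+\omega n|^2\delta_{nm}+\lambda\widehat V_{n-m},\qquad k\in\mathbb R^d.$$
The main new step is Proposition 5. It deduces absolute continuity from a large deviation estimate and a sublinear count of resonances. It needs neither reducibility, nor localization of the dual, nor separation of eigenvalues. Discarding eigenvalue branches of small slope is an idea used for the one-dimensional density of states in [GS], and more recently in [HSY].

The multiscale analysis is a weighted form of the Cartan method of Bourgain, Goldstein and Schlag [BGS]. Counting resonances in planar sets without segments is an idea of Bourgain and Kachkovskiy [BK]. The removal of frequencies follows Bourgain [B]; see also [JLS]. The determinant condition at high energy is adapted from [KPS]. We prove all the versions that we use.

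## 2. Two tools

On $\mathbb Z^b$ we use the sup norm and write $B_R=\{|n|\le R\}$. Fix $0<\gamma\le1$ with $|\widehat V_n|\le Ce^{-4\gamma|n|}$.

### Semi-algebraic sets

A set has *complexity at most* $D$ if it is a Boolean combination of sign conditions on at most $D$ polynomials of degree at most $D$. The complexity of a function is that of its graph. The number of variables will always be bounded in terms of $b,d$, and so are the exponents $C$ in the following standard facts [BPR], where $D\ge2$.

**(S1)** A first-order formula of bounded length, applied to sets of complexity at most $D$, defines a set of complexity at most $D^C$. This covers projections, limits, derivatives and distance functions. It also gives sections of projections of bounded sets: choose the midpoint of the first component, one coordinate at a time.

**(S2)** Any $D$ polynomials of degree at most $D$ realize at most $D^C$ sign patterns. A set of complexity $D$ has null boundary, and has a cylindrical decomposition into at most $D^C$ cells of complexity at most $D^C$. A function of complexity $D$ is $C^2$ off a closed null set of complexity at most $D^C$.

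Consequently, on any line, the domain of a function $F$ of complexity $D$ splits into at most $D^C$ points and intervals on which $F$ is $C^1$ and monotone. If the domain lies in $[-L,L]^p$ with $L\ge1$, the almost everywhere gradient therefore satisfies
$$\int|\nabla F|\le (DL)^C\sup|F|.\tag{2}$$
Let $S\subset[-L,L]^p$ have complexity $D$, and let $\eta\le1$. Applying (2) to $\min(\operatorname{dist}(\cdot,\partial S),\eta)$ gives
$$|\{\operatorname{dist}(\cdot,\partial S)<\eta\}|\le(DL)^C\eta.\tag{3}$$

By Descartes' rule, the number of negative eigenvalues of a Hermitian matrix is determined by the signs of the coefficients of its characteristic polynomial. So if the matrix has size at most $D$ and polynomial entries of degree at most $D$, its ordered eigenvalues have complexity at most $D^C$.

### Cartan's estimate

**Lemma 1.** Let $M(t)$, $|t|\le12r$, be a holomorphic family of square matrices, or of operators of the form identity plus compact. Let $s,h\ge1$. Assume that:

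- $M(0)$ has at most $s$ singular values below $a$;
- $\|M(t)-M(0)\|\le a/2$ for all $t$;
- $\|M(t_1)^{-1}\|\le e^h/a$ for some complex $t_1$ with $|t_1|\le r$.

Then, for $\Theta>0$,
$$|\{t\in[-r,r]:\|M(t)^{-1}\|>e^\Theta/a\}|\le Cre^{-c\Theta/(sh)}.$$

*Proof.* Rescale so that $a=1$. The polar decomposition gives $F$ of rank at most $s$ with $\|F\|\le1$ and $\|(M(0)+F)^{-1}\|\le1$. Hence $Y=(M+F)^{-1}$ has norm at most $2$, and
$$M^{-1}=(1-YF)^{-1}Y,\qquad(1-YF)^{-1}=1+M^{-1}F.$$
At most $2s$ singular values of $1-YF$ differ from $1$, and all are at most $3$. So the holomorphic function $g=9^{-s}\det(1-YF)$ satisfies $|g|\le1$ and $|g(t_1)|\ge e^{-Csh}$. On the set in question $|g|\le2e^{-\Theta}$. Now apply Cartan's lower bound for scalar functions [L, §11.3], centered at $t_1$. ∎

## 3. Multiscale analysis

We equip $\mathbb R^d$ with one of two families of norms,
$$\|\mathbf v\|_k=|\mathbf v|+|k\cdot\mathbf v|\qquad\text{or}\qquad\|\mathbf v\|_k=|\mathbf v|.$$
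The first satisfies $\|\cdot\|_{k'}\le(1+|k-k'|)\|\cdot\|_k$. Consider matrices $T(k)$ on $\mathbb Z^b$ with the following properties.

**(T1)** $T(k+\omega l)_{nm}=T(k)_{n+l,m+l}$, and $|T(k)_{nm}|\le C_0e^{-3\gamma|n-m|}$ for $n\ne m$.

**(T2)** If $\|\mathbf v\|_k\le1$, the entries of $T(k+t\mathbf v)$ are holomorphic in $|t|\le1/C_0$, and
$$|T(k+t\mathbf v)_{nm}-T(k)_{nm}|\le C_0|t|(1+|n|)e^{-3\gamma|n-m|}.$$

With the first family of norms, $T=\widehat H-E$ has these properties uniformly in $E\in\mathbb R$ and $|\lambda|\le1$. By Schur's test, the off-diagonal part of $e^\phi Te^{-\phi}$ is bounded uniformly over $2\gamma$-Lipschitz weights $\phi$.

Fix $0<\beta\le1/6$, then an integer $A\ge1$, then a large integer $K\ge2A/\beta$. Put
$$N_j=2^{K^j},\qquad\gamma_j=\gamma(1+1/j),\qquad\eta_j=e^{-N_j^\beta},\qquad\delta_j=e^{-N_j^A}.$$
Throughout, $j$ is large. In Lemma 2 and Proposition 3 the threshold depends only on $b,d,\gamma,C_0,\beta,A,K$, and also on $\|\omega\|$ if the first family of norms is used.

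Call $k$ *$j$-good* if, for some integer $R\in[N_j,N_j^A]$,
$$\|e^{-\gamma_j|\cdot|}u\|\le e^{R^{1-\beta}}\|1_{B_{2R}}e^{-\gamma_j|\cdot|}T(k)u\|\quad\text{for all }u\in\ell^2(B_R).\tag{4}$$
Let $X_j$ be the set of $k$ that are not $j$-good. Condition (4) says that a Hermitian form is nonnegative. Thus, for $T=\widehat H-E$, the set $X_j$ has complexity at most $N_j^{CA}$, jointly in $(k,\omega,E,\lambda)$.

Fix $q\in\{1,d\}$. A *test ball* at $k$ is a set $k+\{\mathbf v\in F:\|\mathbf v\|_k\le1\}$, where $F$ is a $q$-dimensional subspace. We say that $X_j$ is *thin* if it occupies a fraction at most $\eta_j$ of every test ball. We also use the following counting property.

**(C$_j$)** For every $k$ there is an integer $R\in[N_j,N_j^A]$ such that
$$\#\{n\in B_R:k+\omega n\in X_{j-2}\}\le R^{1-3\beta}.$$

**Lemma 2.** Suppose that $k+\omega m\notin X_j$ for all $m\in G\subset\mathbb Z^b$, and put $G^+=G+B_{N_j^A}$. For finitely supported $u$ and $\gamma_{j+1}$-Lipschitz $\phi$,
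$$\|1_Ge^\phi u\|\le\delta_j^{-1/10}\|1_{G^+}e^\phi T(k)u\|+e^{-\sqrt{N_j}}\|e^\phi u\|.$$

*Proof.* For $m\in G$ take the radius $R$ from (4), and let $\chi=1_{m+B_R}$. We have $T\chi u=\chi Tu+[T,\chi]u$. The entry $[T,\chi]_{ln}$ vanishes unless exactly one of $l,n$ lies in $m+B_R$, and then
$$|l-m|+|l-n|\ge\max(R,|n-m|).$$
Apply (4) to $\chi u$ and bound the $\ell^2$ norm by the $\ell^1$ norm:
$$|u_m|\le e^{R^{1-\beta}}\sum_n\Big(e^{-\gamma_j|n-m|}|(1_{G^+}Tu)_n|+Ce^{-\gamma_j\max(R,|n-m|)}|u_n|\Big).$$
Multiply by $e^{\phi(m)}\le e^{\phi(n)+\gamma_{j+1}|n-m|}$, and put $\epsilon=\gamma_j-\gamma_{j+1}=\gamma/(j^2+j)$. The two resulting kernels are at most
$$e^{N_j^{A(1-\beta)}}e^{-\epsilon|n-m|}\qquad\text{and}\qquad Ce^{-\epsilon N_j/4}e^{-\epsilon|n-m|/2}.$$
Young's inequality finishes the proof. ∎

**Proposition 3.** If $X_{j-1}$ is thin and (C$_j$) holds, then $X_j$ is thin.

*Proof.* Let $r=\delta_{j-2}$. Cover a test ball at $k_*$ by at most $(3/r)^q$ balls $\mathcal B$ of radius $r$ in the norm $\|\cdot\|_{k_*}$, with centers in the test ball. It suffices to show that $X_j$ occupies a fraction at most $3^{-q}\eta_j$ of each.

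Let $k_0$ be the center of $\mathcal B$, and take $R$ from (C$_j$) at $k_0$. Define
$$S(k)=1_{B_{2R}}e^{-\gamma_j|\cdot|}T(k)e^{\gamma_j|\cdot|}\colon\ \ell^2(B_R)\to\ell^2(B_{2R}).$$
Lemma 2 at level $j-2$ shows that $S(k_0)$ is bounded below by $r^{1/10}/2$ on vectors supported on the $(j-2)$-good sites. These form a subspace of codimension at most $s=R^{1-3\beta}$. By (T2), $\|S(k)-S(k_0)\|\le CRr$ on $\mathcal B$. So every $S(k)$ with $k\in\mathcal B$ has at most $s$ singular values below $a=r^{1/10}/4$.

For $n\in B_R$, the set $\mathcal B+\omega n$ lies in a test ball at $k_0+\omega n$, of measure at most $(CR/r)^q|\mathcal B|$. Since $(3R)^b(CR/r)^q\eta_{j-1}<1$, there is $k_1\in\mathcal B$ with $k_1+\omega n\notin X_{j-1}$ for all $n\in B_R$. By Lemma 2 at level $j-1$, $S(k_1)$ is bounded below by $\delta_{j-1}^{1/10}/2$.

Write $S(k_1)=U|S(k_1)|$ with $U$ an isometry. For a unit direction $\mathbf v$ of the test ball, put $M(t)=U^*S(k_1+t\mathbf v)$. If $k_1+t\mathbf v\in X_j$, then $\|M(t)^{-1}\|>e^{R^{1-\beta}}$. Apply Lemma 1 with radius $2r$, $h=N_{j-1}^A$ and $\Theta=R^{1-\beta}/2$:
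$$|\{|t|\le2r:k_1+t\mathbf v\in X_j\}|\le Cr\exp(-cR^{2\beta}/N_{j-1}^A)\le Cr\exp(-cN_j^{3\beta/2}).$$
Integrating in polar coordinates about $k_1$ gives the required bound. ∎

For $T=\widehat H-E$, diagonal dominance in (4) gives
$$k\in X_j\ \Longrightarrow\ \big||k+\omega n|^2-E\big|\le C|\lambda|+e^{-N_j^{1-\beta}}\ \text{ for some }n\in B_{N_j}.\tag{5}$$

**Lemma 4.** Let $T=\widehat H-E$ and fix a large $j$. If $|\lambda|$ is small enough, then $X_j$ is thin for every $E\in\mathbb R$.

*Proof.* Let $\|\mathbf v\|_k=1$ and $n\in B_{N_j}$. The polynomial $t\mapsto|k+\omega n+t\mathbf v|^2-E$ has a linear or quadratic coefficient of modulus at least $c/N_j$. It therefore has modulus at most $\delta$ on a subset of $[-1,1]$ of measure at most $C(N_j\delta)^{1/2}$. Take $\delta=2e^{-N_j^{1-\beta}}$, sum over $n$ and use (5). For $q=d$, integrate over $\mathbf v$. ∎

## 4. A criterion for absolute continuity

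**Proposition 5.** Fix $\omega,\lambda,V$ and a compact interval $J$, and let $T=\widehat H-E$. Suppose there is $j_0$ such that $X_j$ is thin and (C$_j$) holds for all $j\ge j_0$ and $E\in J$. Then, for every $\theta$, the spectrum of $H$ in the interior of $J$ is purely absolutely continuous.

*Proof.* Functions $f$ with $\hat f=1_Q$, for $Q$ a cube, span a dense subspace. Let $\mu$ be the spectral measure of such an $f$, and let $\mathcal P_\delta$ be the Poisson kernel. For each compact interval $J'$ in the interior of $J$ we prove
$$\|(\mathcal P_{\delta_j}-\mathcal P_{\delta_{j+1}})*\mu\|_{L^1(J')}\le\eta_j^{\,c}\tag{6}$$
for large $j$. The right side is summable. So $\mathcal P_{\delta_j}*\mu$ converges in $L^1(J')$, and $\mu$ is absolutely continuous inside $J'$.

Put $L=2N_{j+2}^A$, which is polynomial in $N_j$. Let $H_\Lambda(k)$ be the restriction of $\widehat H(k)$ to $\Lambda=B_L$. For $\delta\in\{\delta_j,\delta_{j+1}\}$, $E\in J$ and $z=E\pm i\delta$, set
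$$u(k)=(H_\Lambda(k)-z)^{-1}\mathbf e_0,$$
where $\mathbf e_0$ is the unit vector at the origin. Then $\|u\|\le1/\delta$.

**Step 1: $|u_n(k)|\le\delta^4$ for all $k$ and all $|n|>L/2$.**

Let $\ell=\lceil N_{j+2}^{2\beta}\rceil$, so that $e^{-\gamma\ell}\le\delta^{10}$. By (C$_{j+2}$) and the pigeonhole principle, some shell
$$G=\{n:||n|-R_0|\le\ell\}\subset B_{L/2}\setminus\{0\}$$
consists of $j$-good sites. Use Lemma 2 with $\phi(n)=-\gamma\,||n|-R_0|$. On $\Lambda\supset G^+$ we have $Tu=\mathbf e_0\pm i\delta u$, and outside $G$ we have $e^\phi\le e^{-\gamma\ell}$. Hence
$$\|e^\phi u\|\le\delta^{-1}e^{-\gamma\ell}+\delta_j^{-1/10}\big(e^{-\gamma\ell}+\delta\|e^\phi u\|\big)+\tfrac14\|e^\phi u\|,$$
which gives $\|e^\phi u\|\le4\delta^9$.

Let $\chi=1_{|n|>R_0}$. Then $(H_\Lambda-z)\chi u=[H_\Lambda,\chi]u$, and the right side has norm at most $C\|e^\phi u\|$. Thus $\|\chi u\|\le C\delta^8$.

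**Step 2: reduction to finitely many bands.**

Define
$$\psi(x)=(2\pi)^{-d/2}\sum_{n\in\Lambda}e^{in\cdot\theta}\int_Qu_n(k)e^{i(k+\omega n)\cdot x}\,dk.$$
In $(H-z)\psi-f$, only indices outside $\Lambda$ remain. Plancherel's theorem and Step 1 give
$$\|(H-z)\psi-f\|\le C\sum_{n\notin\Lambda}\sum_{m\in\Lambda}|\widehat V_{n-m}|\sup_k|u_m(k)|\le\delta^2.$$
Therefore $\|\psi-(H-z)^{-1}f\|\le\delta$.

Let $E_1(k)\le E_2(k)\le\cdots$ be the eigenvalues of $H_\Lambda(k)$. Let $\Pi_l(k)$ be the spectral projection for $E_l(k)$, but set $\Pi_l(k)=0$ if $E_l(k)=E_{l-1}(k)$. The projection is the limit of $(E_l-x)(H_\Lambda-x)^{-1}$ as $x\to E_l$. By Cramer's rule and (S1), its entries have complexity at most $L^C$, as does $E_l$.

With $Q_n=Q\cap(Q-\omega n)$, define a complex measure $\nu$ by
$$\int\Phi\,d\nu=\sum_{n\in\Lambda}\sum_le^{in\cdot\theta}\int_{Q_n}\Phi(E_l(k))\,\Pi_l(k)_{n0}\,dk.$$
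It has total variation at most $L^C$, and it is the same for both values of $\delta$. Also $\langle f,\psi\rangle=\int(x-z)^{-1}d\nu(x)$. Subtracting the results for $z=E\pm i\delta$ gives
$$\sup_J|\mathcal P_\delta*(\mu-\nu)|\le C\delta.\tag{7}$$

Let $\kappa=\delta_j^{1/2}$. Let $\mathcal F_l\subset Q$ be the set where $E_l$ is differentiable and $|\partial_iE_l|<\kappa$ for all $i$. Write $\nu=\nu_0+\nu_1$, where $\nu_0$ collects the integrals over $Q_n\cap\mathcal F_l$.

**Step 3: $\nu_1$ has a density of bounded variation.**

Up to a null set, $Q_n\setminus\mathcal F_l$ splits into $d$ sets of complexity at most $L^C$, with $|\partial_iE_l|\ge\kappa$ on the $i$th. On that set, for $\Phi\in C^1_c(\mathbb R)$,
$$\Phi'(E_l)(\Pi_l)_{n0}=\frac{(\Pi_l)_{n0}}{\partial_iE_l}\,\partial_i[\Phi(E_l)].$$
The fraction is bounded by $1/\kappa$. On each line parallel to the $i$th axis, its domain splits into at most $L^C$ points and intervals on which its real and imaginary parts are $C^1$ and monotone. Integrating by parts on these intervals gives
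$$\Big|\int\Phi'\,d\nu_1\Big|\le L^C\kappa^{-1}\|\Phi\|_\infty.$$
So $\nu_1$ has a density $g$ with $\|g(\cdot-x)-g\|_1\le L^C\min(1,|x|/\kappa)$. It follows that
$$\|\mathcal P_\delta*g-g\|_1\le L^C(\delta/\kappa)^{1/2}\le L^C\delta_j^{1/4}.\tag{8}$$

**Step 4: $\nu_0$ has little mass in $J$.**

Let $E\in J$ and $k\notin X_j(E)$. Let $\varphi$ be a unit eigenvector of $H_\Lambda(k)$ with eigenvalue within $\kappa$ of $E$. Lemma 2 with $G=\{0\}$ and $\phi=0$ gives
$$|\varphi_0|\le\delta_j^{-1/10}\kappa+e^{-\sqrt{N_j}}\le\eta_j.$$
Thinness implies $|X_j(E)\cap Q|\le C\eta_j$ (use polar coordinates if $q=1$). Consequently
$$\int_Q1_{\{|E_l(k)-E|\le\kappa\}}\,\Pi_l(k)_{00}\,dk\le C\eta_j\qquad(E\in J).\tag{9}$$

Partition $Q$ into cubes of side $h\asymp\eta_j^{1/(d+1)}$. By (3), the cubes meeting $\partial\mathcal F_l$ have total volume at most $L^Ch$. On a cube contained in $\mathcal F_l$, the function $E_l$ oscillates by at most $\kappa$. If it takes a value in $J$ there, we apply (9) with that value. Summing over cubes,
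$$\int_{\mathcal F_l}1_J(E_l)(\Pi_l)_{00}\,dk\le L^Ch+Ch^{-d}\eta_j\le L^C\eta_j^{1/(d+1)}.$$
Since $|(\Pi_l)_{n0}|^2\le(\Pi_l)_{00}$, the Cauchy–Schwarz inequality gives $|\nu_0|(J)\le L^C\eta_j^{1/(2d+2)}$. Hence
$$\|\mathcal P_\delta*\nu_0\|_{L^1(J')}\le L^C\big(\eta_j^{1/(2d+2)}+\delta\big).$$
Together with (7) and (8), this proves (6). ∎

## 5. Proof of Theorem B

**Lemma 6.** Let $X\subset\mathbb R^2$ be bounded, of complexity $D$, and contain no segment of length $\eta$. Let $Y\subset X$ have all mutual distances greater than $3\eta$. Then $Y$ is a union of at most $D^C$ sets, each of which has at most two points or is the vertex set of a strictly convex polygon.

*Proof.* Decompose $X$ into at most $D^C$ points, vertical intervals, graphs and bands $\{x\in I,\ f(x)<y<g(x)\}$. After subdividing, all the functions involved are $C^2$ and either convex or concave. A point or vertical interval contains at most one point of $Y$. Consider a band.

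If $f$ is convex and $g$ is concave, the band is convex, so it contains at most one point of $Y$. If $f$ is concave and $g$ is convex, then over each compact interval an affine function lies strictly between them. Any two points of the band are then joined by three segments inside it. Again it contains at most one point of $Y$.

Suppose that both are convex. Distinct points $P,P'\in Y$ in the band have distinct abscissae, say $x<x'$. The segment $PP'$ lies above the graph of $f$. If its slope were at most $g'(x)$, or at least $g'(x')$, it would lie strictly below a tangent to $g$, and hence inside the band. This is impossible, so
$$g'(x)<\operatorname{slope}(PP')<g'(x').$$
Thus the slopes of consecutive chords increase strictly. The same inequality holds on a convex graph, and the concave cases follow by reflection. ∎

We combine this with Jarník's argument. Take a strictly convex polygon of diameter at most $L$ whose edge vectors differ pairwise by at least $\epsilon\le L$. At most $\pi L/h$ edges are longer than $h$, and at most $C(1+h/\epsilon)^2$ are not. Optimizing over $h$,
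$$\#\text{vertices}\le C(L/\epsilon)^{2/3}.\tag{10}$$

We may assume $\tau\ge1$. Take $q=1$, $\beta=(1-2\tau/3)/6\le1/18$ and $A=\lceil5/\beta\rceil$.

**Lemma 7.** Assume (1), and let $T=\widehat H-E$ with $|\lambda|\le1$. If $X_{j-2}$ is thin, then (C$_j$) holds. The threshold for $j$ is independent of $E$ and $\lambda$.

*Proof.* Write $N=N_j$. The bounded set $X_{j-2}$ contains no segment of length $3\eta_{j-2}$. For $R\le N^A$, the points $k+\omega n$ with $n\in B_R$ are $cR^{-\tau}$-separated. If $K$ is large, Lemma 6 splits those lying in $X_{j-2}$ into at most $N^\beta$ polygons, counting sets of at most two points as polygons. By (1), the edge vectors of each polygon are also $cR^{-\tau}$-separated.

*Case $E\le N^{40}$.* By (5), $X_{j-2}$ has diameter at most $N^{21}$. Take $R=N^A$. By (10), the count is at most
$$CN^\beta(N^{21}R^\tau)^{2/3}=CN^{14+\beta}R^{1-6\beta}\le R^{1-3\beta}.$$

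*Case $E>N^{40}$.* Take $R=N$. By (5), the sites $m\in B_N$ to be counted fall into at most $(3N_{j-2})^b\le N^\beta$ classes. In each class $|k+\omega(m+n)|^2=E+O(1)$ for a fixed $n$. Choose $m_0$ in a class and let $\xi=k+\omega(m_0+n)$. For $m$ in that class, $\omega(m-m_0)$ lies within $CN^{-18}$ of the line $\xi^\perp$.

Suppose three of the differences $m-m_0$ were linearly independent. Their integer combinations with coefficients in $[0,N^6)$ would give $N^{18}$ distinct vectors. The images under $\omega$ would lie within $CN^{-12}$ of a segment of length $CN^7$, and would be $cN^{-21/2}$-separated by (1). There is room for only $CN^{35/2}$ such points.

So each class lies in an affine plane in $\mathbb R^b$. Suppose at least three of its sites map to vertices of one polygon. Then $\omega$ is injective on that plane, and those sites form a strictly convex polygon with integer edge vectors. By (10) there are at most $CN^{2/3}$ of them. The total count is at most $CN^{2/3+2\beta}\le N^{1-3\beta}$. ∎

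For small $|\lambda|$, Lemma 4 makes two consecutive sets $X_{j_0},X_{j_0+1}$ thin for all $E$. Lemma 7 and Proposition 3 then give (C$_j$) and thinness for all $j\ge j_0+2$. Proposition 5 proves Theorem B. ∎

## 6. Proof of Theorem C

Keep $q,\beta,A$ from Section 5. The operators $H^\varepsilon$, $0<\varepsilon\le1$, are uniformly bounded below [CGG, Lemma 5.1]. So we may restrict $E$ to a fixed compact interval.

Put $\alpha=1/\varepsilon$, and write the dual lattice as $\mathbb L^*=\Xi\mathbb Z^2$. For $n=(p,p')\in\mathbb Z^2\times\mathbb Z^2$ let $\omega n=\Xi(p+\alpha p')$. Then (1) holds uniformly in the admissible $\alpha$. The potential has Fourier coefficients $\alpha\hat v_n+\widehat W_n$, where $|\hat v_n|+|\widehat W_n|\le Ce^{-4\gamma|n|}$. Here $\hat v_n=0$ if $p'=0$, and $\widehat W_n=0$ if $p'\ne0$.

**Normalization.** Let $w$ be the diagonal matrix with entries $w_n=(1+|k+\omega n|^2)^{1/2}$, and put
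$$T(k)=w^{-1}(\widehat H(k)-E)w^{-1}=1+\mathcal K(k).$$
If $\hat v_{n-m}\ne0$, then $\alpha\le C(1+|n-m|)\max(w_n,w_m)$. Therefore
$$|\mathcal K_{nm}|\le Ce^{-3\gamma|n-m|}/\min(w_n,w_m).$$
Also $w_n(k+t\mathbf v)=w_n(k)(1+O(|t|))$ for $|\mathbf v|\le1$ and small complex $t$. So (T1) and (T2) hold with the Euclidean norm, uniformly in $\alpha$.

Substituting $wu$ for $u$ in (4) and clearing denominators shows that $X_j$ has complexity at most $N_j^{CA}$. The bound on $\mathcal K$ gives a fixed closed disc $D_0$ such that
$$X_j\subset\bigcup_{n\in B_{N_j}}(D_0-\omega n).\tag{11}$$
If $X_{j-2}$ is thin, apply Lemma 6 and (10) in each of the discs covering it, with $R=N_j$. The count is at most $CN_j^{2\beta+2\tau/3}\le N_j^{1-3\beta}$, so (C$_j$) holds. The induction therefore runs from a scale independent of $\alpha$. It remains to start it.

**The homogenized limit.** Call $(p,p')$ *slow* if $p'=0$ and *fast* otherwise. As $\alpha\to\infty$, each entry of $T(k)$ converges, locally uniformly in $(k,E)$, to that of a Hermitian matrix $T^0(k)=1+\mathcal K^0(k)$. The slow–slow entries are unchanged. The fast–fast entries of $\mathcal K^0$ vanish. For $n=(p,p')$ fast and $m$ slow,
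$$\mathcal K^0_{nm}=\frac{\hat v_{n-m}}{|\Xi p'|\,w_m}.$$
For bounded $k$, and in a small complex neighborhood,
$$|\mathcal K^0_{nm}|\le Ce^{-3\gamma|n-m|}/(1+|n|+|m|).\tag{12}$$
In particular $\mathcal K^0$ is compact.

The Schur complement of $T^0$ on the slow sites is $w^{-1}(H^0_k-E)w^{-1}$. Here $H^0_k$ is the Bloch fiber of the homogenized operator of [CGG],
$$H^0=-\Delta+W-\sum_{p'\ne0}\frac{|v_{p'}(x)|^2}{|\Xi p'|^2},$$
and the $v_{p'}$ are the Fourier coefficients of $v$ in its second variable. So $T^0(k)$ is singular exactly when $E\in\operatorname{spec}H^0_k$.

The set of such $k$ contains no segment, by a variant of Thomas's argument. Otherwise, by the analytic Fredholm theorem, $H^0_{k+t\mathbf v}-E$ is singular for some unit vector $\mathbf v$ and all $t\in\mathbb C$. The singular set is closed and $\mathbb L^*$-periodic, and irrational lines are dense modulo $\mathbb L^*$. So we may assume that $\mathbf v$ is parallel to a vector of $\mathbb L^*$. The components $\xi_\perp$ of $\xi\in k+\mathbb L^*$ normal to $\mathbf v$ then form an arithmetic progression. Choose a large $y$ such that $\pm y$ are at distance at least $c$ from it. Then
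$$|(\xi+iy\mathbf v)\cdot(\xi+iy\mathbf v)|\ge|y+\xi_\perp|\,|y-\xi_\perp|\ge cy.$$
So $H^0_{k+iy\mathbf v}-E$ is invertible, a contradiction.

Now apply Lemma 1 to $T^0(k+t\mathbf v)$, with $k\in D_0$ and $a=1/2$. By (12), $s$ and $r$ can be chosen uniformly. By the previous paragraph and compactness in $(k,\mathbf v,E)$, so can $h$. Hence, on every line,
$$|\{k\in D_0:\|T^0(k)^{-1}\|>e^\Theta\}|\le Ce^{-c\Theta}.\tag{13}$$

For $k\in D_0$ and every $2\gamma$-Lipschitz $\phi$ we also have
$$\|e^\phi T^0(k)^{-1}e^{-\phi}\|\le C(1+\|T^0(k)^{-1}\|).\tag{14}$$
Indeed, by (12) we can write $\mathcal K^0=\mathcal K'+\mathcal K''$, with $\mathcal K'$ supported in a fixed box and $\|e^\phi\mathcal K''e^{-\phi}\|\le1/2$. With $Y=(1+\mathcal K'')^{-1}$, the identity
$$(T^0)^{-1}=Y-Y\mathcal K'Y+Y\mathcal K'(T^0)^{-1}\mathcal K'Y$$
gives (14).

**The initial scales.** Fix a large $j$, let $R=N_j$, and let $k\in X_j$. By (11), $k'=k+\omega n\in D_0$ for some $n\in B_R$. By covariance, (4) concerns a weighted finite block of $T(k')$. As $\alpha\to\infty$, this block converges uniformly to the corresponding block of $T^0(k')$. By (14), the limiting block is bounded below by
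$$c(1+\|T^0(k')^{-1}\|)^{-1}-Ce^{-\gamma R/2},$$
where the last term accounts for the omitted rows. For large $\alpha$, failure of (4) thus forces $\|T^0(k')^{-1}\|\ge ce^{R^{1-\beta}}$. By (13), $X_j$ meets every line in measure at most $CR^4e^{-cR^{1-\beta}}\le\eta_j$.

So two consecutive initial sets are thin for large $\alpha$, and the induction gives thinness and (C$_j$) for all large $j$. Since $w\ge1$, inequality (4) for $T$ implies (4) for $\widehat H-E$. Proposition 5, applied for each fixed $\varepsilon$, proves Theorem C. ∎

## 7. Proof of Theorem A

Take $q=d$ and $\beta=1/6$, so the bound in (C$_j$) is $R^{1/2}$. Let $|\lambda|\le1$, and let $\omega$ range over a fixed unit cube $\Omega\subset\mathbb R^{d\times b}$. We will use the fact that, for large $R$, a subset of $B_R$ with more than $R^{1/2}$ elements contains an $n$ with $|n|\ge R^{1/(3b)}$.

### Energies that are large compared with the scale

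For linearly independent $n_1,\dots,n_d\in\mathbb Z^b$, the determinant $\det(\omega n_1,\dots,\omega n_d)$ is a nonzero integer polynomial in $\omega$ of degree $d$. By the Remez inequality, it has modulus below $\delta$ on a subset of $\Omega$ of measure at most $C\delta^{1/d}$. Put $\tau_0=d(db+1)$. By Borel–Cantelli, almost every $\omega$ satisfies
$$|\det(\omega n_1,\dots,\omega n_d)|\ge c(\omega)\big(\max_i|n_i|\big)^{-\tau_0}\tag{15}$$
for all such tuples.

**Lemma 8.** There is an integer $A_1=A_1(b,d)$ with the following property. If (15) holds, $j$ is large depending on $\omega$, and $E\ge N_j^{2A_1}$, then $X_j$ is thin.

*Proof.* Put $N=N_j$, $\tau_1=\tau_0+d$, $C_1=3b(2\tau_1+4)$, $P_i=N^{C_1^i}$ and $A_1=C_1^{d+1}$. Given $k_0$, let
$$\mathcal R=\{n:\big||k_0+\omega n|^2-E\big|\le N\}.$$
We claim that $\#(\mathcal R\cap B_R)\le R^{1/2}$ for some $R\in\{P_0,\dots,P_d\}$.

If not, choose $n_i\in\mathcal R$ with $P_i^{1/(3b)}\le|n_i|\le P_i$. Put $\xi=k_0+\omega n_0$ and $m_i=n_i-n_0$. Then
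$$\big|2\xi\cdot\omega m_i+|\omega m_i|^2\big|\le2N,\qquad|\xi\cdot\omega m_i|\le CP_i^2.$$
Suppose that $m_1,\dots,m_{i-1}$ are independent and $m_i=\sum_{l<i}a_lm_l$, where $i\le d$. Complete these $i-1$ vectors by coordinate vectors and use (15). This gives $|a|\le CP_{i-1}^{\tau_1}|\omega m_i|$, so
$$|\omega m_i|^2\le2N+CP_{i-1}^2|a|\le2N+CP_{i-1}^{\tau_1+2}|\omega m_i|.$$
It follows that $|m_i|\le CP_{i-1}|a|\le CP_{i-1}^{2\tau_1+3}$, contradicting $|n_i|\ge P_{i-1}^{2\tau_1+4}$.

So $m_1,\dots,m_d$ are independent, and (15) gives $|\xi|\le CP_d^{\tau_1+2}$. This contradicts $|\xi|^2\ge E-N$ and proves the claim.

If the test ball at $k_*$ meets $X_j$, then $|k_*|\ge\sqrt E/2$ by (5). Put $\mathbf v=k_*/|k_*|^2$. In the coordinates $k_*+y+t\mathbf v$ with $y\perp k_*$, the ball lies between the cylinders $\{|y|,|t|\le1/3\}$ and $\{|y|,|t|\le1\}$.

Fix $k_0=k_*+y$ and take $R$ from the claim. Let $M(t)$ be the $B_R\times B_R$ block of $e^{-\gamma_j|\cdot|}T(k_0+t\mathbf v)e^{\gamma_j|\cdot|}$. Then $M(0)$ has at most $R^{1/2}$ singular values below $a=N/2$. For $|t|\le N$, the matrix $M(t)-M(0)$ is diagonal, with entries $2t(1+o(1))$ as $j\to\infty$.

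Take $r=N/200$. The diagonal of $M(ir)$ has imaginary part at least $r$, so $\|M(ir)^{-1}\|\le2/r\le e^6/a$. Lemma 1 with $\Theta=R^{5/6}$ gives
$$|\{|t|\le1:k_0+t\mathbf v\in X_j\}|\le CNe^{-cN^{1/3}}.$$
Integrate over $y$. ∎

### Removing frequencies

**Lemma 9.** Given an integer $r\ge1$, there is an integer $C_2=C_2(b,d,r)$ such that the following holds for large $L$, with $P_i=L^{C_2^i}$. Let $\mathcal A\subset\Omega\times[-L,L]^{dr}$ have complexity at most $L$ and measure at most $1/P_{r+1}$. For all $\omega\in\Omega$ outside a set of measure at most $1/L$,
$$(\omega,\omega n_1,\dots,\omega n_r)\notin\mathcal A$$
whenever $n_i\in\mathbb Z^b$ and $P_i^{1/(3b)}\le|n_i|\le P_i$ for all $i$.

*Proof.* Starting from $\mathcal A_r=\mathcal A$, we construct sets $\mathcal A_i\subset\Omega\times[-L,L]^{di}$ of complexity at most $L^C$ and measure at most $P_{i+1}^{-1/(6b)}$. All exponents $C$ are independent of $C_2$.

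For a tuple $\mathbf n=(n_1,\dots,n_i)$ of the stated sizes, write $\pi_{\mathbf n}(\omega)=(\omega,\omega n_1,\dots,\omega n_i)$. We will ensure that, outside a set of $\omega$ of measure at most $L^{-2}$,
$$\pi_{(n_1,\dots,n_i)}(\omega)\in\mathcal A_i\ \Longrightarrow\ \pi_{(n_1,\dots,n_{i-1})}(\omega)\in\mathcal A_{i-1}\tag{16}$$
for all tuples. The lemma follows, because $rL^{-2}+|\mathcal A_0|\le1/L$.

Let $p=db+di$. Every point of $\mathcal A_i$ lies within $\eta=CP_{i+1}^{-1/(6bp)}$ of $\partial\mathcal A_i$. For $a\in\mathbb R^p$ with $|a|<\eta$, put
$$g=\min\big(\operatorname{dist}(\cdot,\partial\mathcal A_i+a),2\eta\big).$$
There is a closed null set $Z\supset\partial\mathcal A_i$ of complexity at most $L^C$, independent of $a$, such that $g$ is $C^1$ off $Z+a$. On $\mathcal A_i\setminus(Z+a)$ we have $|\nabla g|=1$. By Fubini's theorem we can fix $a$ so that $\pi_{\mathbf n}(\omega)\notin Z+a$ for all $\mathbf n$ and almost every $\omega$.

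By (2), $\int_\Omega|\nabla(g\circ\pi_{\mathbf n})|\le P_i^C\eta$. There are at most $P_i^C$ tuples. So, if $C_2$ is large, $|\nabla(g\circ\pi_{\mathbf n})|\le1$ for all $\mathbf n$ outside a set of measure at most $L^{-2}$.

Write points of $\mathbb R^p$ as $(x,y)$, where $y\in\mathbb R^d$ is the last block. Differentiate $g\circ\pi_{\mathbf n}$ in the column of $\omega$ that multiplies the largest coordinate of $n_i$. For nonexceptional $\omega$ this gives $|n_i|\,|\nabla_yg|\le CP_{i-1}$ at $\pi_{\mathbf n}(\omega)$. Thus, at that point,
$$|\nabla_yg|\le\epsilon:=CP_{i-1}P_i^{-1/(3b)}.$$
Define $\mathcal A_{i-1}$ to be the $x$-projection of
$$\{(x,y)\in\mathcal A_i\setminus(Z+a):|\nabla_yg|\le\epsilon\}.$$
Then (16) holds.

To bound its measure, take a section $y(x)$ of this projection of complexity at most $L^C$, and let $F(x)=g(x,y(x))$. Almost everywhere on $\mathcal A_{i-1}$,
$$\tfrac12\le|\nabla_xg|\le|\nabla F|+\epsilon\|Dy\|.$$
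Integrating and using (2) gives $|\mathcal A_{i-1}|\le L^C(\eta+\epsilon)\le P_i^{-1/(6b)}$ for large $C_2$. ∎

**Lemma 10.** There are $A,K$, depending only on $b,d$, such that the following holds for large $j$ and all $\omega\in\Omega$ outside a set of measure at most $1/N_j$. Whenever $|\lambda|\le1$, $E<N_j^{2A_1}$ and $X_{j-2}$ is thin, (C$_j$) holds.

*Proof.* Let $L=N_j^{A_1+1}$ and $\eta=\eta_{j-2}^{1/(2d)}$, so $\eta$ is smaller than any fixed negative power of $L$. For $z=(k,E,\lambda)$ define
$$S_{\omega,z}=\{y\in[-L,L]^d:k+y\in X_{j-2}\},$$
but replace this set by $\varnothing$ if it contains a ball of radius $\eta$. No replacement occurs when $X_{j-2}$ is thin. For an integer $r$ to be chosen, put
$$\mathcal A=\{(\omega,y_1,\dots,y_r):\omega\in\Omega,\ \exists z\ \ y_1,\dots,y_r\in S_{\omega,z}\}.$$
By (S1), both $S$ and $\mathcal A$ have complexity at most $L$ once $K$ is large in terms of $A$ and $r$.

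Fix $\omega$ and cover $[-L,L]^d$ by a grid of cubes of side $\eta$. By (3), the cubes meeting a given $S_{\omega,z}$ have total volume at most $L^C\eta$. By (S1) and (S2), as $z$ varies, this collection of cubes takes at most $(L/\eta)^C$ values. Neither exponent depends on $r$, $A$ or $K$. The section of $\mathcal A$ over $\omega$ therefore has measure at most
$$(L/\eta)^C(L^C\eta)^r\le\eta$$
for a suitable $r=r(b,d)$. So Lemma 9 applies. Put $A=(A_1+1)C_2^r$, and then choose $K$.

Suppose that the hypotheses hold but (C$_j$) fails at $k$. By (5), $X_{j-2}$ lies in the ball of radius $2N_j^{A_1}$ about the origin. Failure at $R=N_j$ gives $|k|\le3N_j^{A_1}$. Failure at $R=P_1,\dots,P_r$ gives $n_i$ with $P_i^{1/(3b)}\le|n_i|\le P_i$ and $k+\omega n_i\in X_{j-2}$. Then $|\omega n_i|\le L$, so $(\omega,\omega n_1,\dots,\omega n_r)\in\mathcal A$. Hence $\omega$ belongs to the exceptional set of Lemma 9. ∎

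### Proof of (a) and (b)

By Borel–Cantelli, for almost every $\omega$ there is $j_0$ such that Lemmas 4, 8 and 10 and Proposition 3 apply for all $j\ge j_0$.

The sets $X_{j_0}$ and $X_{j_0+1}$ are thin in each of two situations:

- $|\lambda|$ is small and $E$ is arbitrary, by Lemma 4;
- $|\lambda|\le1$ and $E\ge E_*:=N_{j_0+1}^{2A_1}$, by Lemma 8.

In either situation we proceed by induction on $j$. If $E\ge N_j^{2A_1}$, then $X_j$ is thin by Lemma 8. Otherwise Lemma 10 gives (C$_j$), and Proposition 3 gives thinness. On any compact energy interval the second alternative holds for all large $j$. Proposition 5 now proves (a) and (b). ∎

### Proof of (c)

The diagonal symbol $|k|^2$ is replaced by $2\sum_i\cos k_i$. Conditions (T1) and (T2) hold with the Euclidean norm. The set where the symbol is within $\delta$ of $E$ meets any unit ball in measure at most $C\sqrt\delta$, so Lemma 4 holds. Lemma 8 is not needed.

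For the semi-algebraic arguments, reduce each entry of $k$, $\omega$ and $y_i$ modulo $2\pi$ to a number $x\in(-\pi,\pi]$, and use the coordinate $\tan(x/4)$. This change of variable is bi-Lipschitz. Its derivative, $\cos x$ and $\sin x$ are all rational in the new coordinate. So $X_j$ again has complexity at most $N_j^{CA}$.

In Lemma 9, the maps $\pi_{\mathbf n}$ now have complexity at most $P_i^C$. They are smooth off a null set, and each partial derivative is the old one up to a factor bounded above and below. These are the only properties used in that proof. Lemma 10 follows for all $E$, since the reduced variables $y_i$ are bounded.

In Proposition 5, take $Q\subset(-\pi,\pi]^d$ and interpret $Q_n$ modulo $2\pi$. The functions $E_l$, $\partial_iE_l$ and $\Pi_l$ have complexity at most $L^C$ in the new coordinates. Monotonicity along coordinate lines and estimate (3) survive the change of variables, so the proof is unchanged. The induction used for (a) now proves (c). ∎
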